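\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\sA}{\mathsf A}
\newcommand{\sV}{\mathsf V}
\newcommand{\tr}{\mathfrak t}
\newcommand{\rH}{\mathrm H}
\newcommand{\rN}{\mathrm N}
\newcommand{\Zp}{\mathbf Z_p}
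\newcommand{\Fq}{\mathbf F_q}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\GL}{GL}

\title[Koszul duality for isogenies]{Integral transfers and Koszul duality for isogenies of $p$-divisible groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom

\begin{abstract}
Let $G$ be a $p$-divisible group of height $n$ and arbitrary dimension. Chains of finite subgroups of total order $p^d$ give a modular isogeny complex, whose terms are derived direct images. We prove that this complex is split exact below its top degree, and contractible for $d>n$. In dimension one this is Rezk's theorem that the ring of power operations in Morava $E$-theory is Koszul; the present proof uses no topology. The general case includes all abelian schemes, for which the subgroup schemes are neither finite nor flat and have nonzero higher direct images.

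The contraction is built from integral transfers along the maps that forget a subgroup. The same transfers define a Yang--Baxter operator whose Nichols algebra is the ring of power operations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a $p$-divisible group of height $n\geq1$ over a $\Zp$-scheme. The chains
\[
 0\subsetneq H_1\subsetneq\cdots\subsetneq H_q\subset G,\qquad |H_q|=p^d,
\]
of finite locally free subgroups are parametrized by projective schemes, and forgetting members of a chain leads to a cochain complex. For the universal deformation of a one-dimensional formal group, this complex is dual to the weight-$d$ bar complex of the ring of additive power operations in Morava $E$-theory. Ando, Hopkins and Strickland conjectured that this ring is Koszul, with a resolution of length $n$. Rezk proved this by homotopy theory \cite{RezkKoszul}, and gave a geometric proof for elliptic curves by explicit calculation \cite{RezkModular}.

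We show that the Koszul property holds for isogenies of all $p$-divisible groups. The starting point is Taccani's observation that, in dimension one, the generic trace along a flag-forgetting map is integral although the map is not flat \cite[Theorem~D]{Taccani}. We construct such transfers in every dimension and turn them into a contracting homotopy.

Let $\cB$ be the stack of $p$-divisible groups of height $n$ over $\Zp$, with no condition on the dimension. Let $X_d$ classify pairs $(G,H)$ with $|H|=p^d$. Its source and target maps $s,t:X_d\to\cB$ record $G$ and $G/H$, and define the Hecke functors
\[
 \sA_d=Rs_*Lt^*:D(\cB)\longrightarrow D(\cB),\qquad \sA_0=1,\qquad \sV=\sA_1 .
\]
For a composition $\alpha=(\alpha_1,\ldots,\alpha_q)$, the functor $\sA_\alpha=\sA_{\alpha_1}\cdots\sA_{\alpha_q}$ is cohomology along the derived space of chains with steps of orders $p^{\alpha_i}$. We work in the additive category $\cE$ of exact endofunctors and homotopy classes of natural transformations. The space of chains of type $(a,1)$ turns out to be classical, so forgetting its smaller subgroup gives a map $\phi_a:\sA_{a+1}\to\sA_a\sV$.

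\begin{maintheorem}\label{thm:A}
The maps $\phi_{a,1}=\phi_a$ extend uniquely to a coassociative family $\phi_{a,b}:\sA_{a+b}\to\sA_a\sA_b$, $a,b\geq1$. For $d\geq1$, let $\cK_d$ be the resulting isogeny complex
\[
 \sA_d\longrightarrow\bigoplus_{a+b=d}\sA_a\sA_b\longrightarrow\bigoplus_{a+b+c=d}\sA_a\sA_b\sA_c\longrightarrow\cdots\longrightarrow\sV^d
\]
in degrees $1,\ldots,d$, where all indices are positive. Its last differential has a cokernel $\Lambda^d$, which is a direct summand of $\sV^d$, and
\[
 \boxed{\cK_d\longrightarrow\Lambda^d[-d]\ \text{ is a chain homotopy equivalence.}}
\]
Moreover, the Koszul complex $0\to\sA_d\to\sA_{d-1}\Lambda^1\to\cdots\to\sA_1\Lambda^{d-1}\to\Lambda^d\to0$ is contractible.
\end{maintheorem}

By uniqueness, the $\phi_{a,b}$ are the usual forgetful pullbacks whenever the spaces of chains are classical. They are also the maps induced by any associative composition law for derived isogenies that extends the classical one.

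\begin{maintheorem}\label{thm:B}
For $d\leq n$, the complex $\Lambda^d(\cO_\cB)$ is perfect of rank $p^{d(d-1)/2}\binom nd_p$. For $d>n$,
\[
 \boxed{\Lambda^d=0.}
\]
Thus $\cK_d$ is contractible for $d>n$. For every $d\geq1$ there is a split exact sequence
\begin{equation}\label{eq:resolution}
 0\longrightarrow\sA_d\longrightarrow\sA_{d-1}\Lambda^1\longrightarrow\cdots\longrightarrow\sA_{d-n}\Lambda^n\longrightarrow0,
\end{equation}
where $\sA_a=0$ for $a<0$.
\end{maintheorem}

The sequence \eqref{eq:resolution} lifts Tamagawa's identity for the Hecke series of $\GL_n(\mathbf Q_p)$ \cite{Tamagawa} to functors on coherent complexes at the prime $p$ itself. Since it splits, it survives every base change and every additive functor. For a $p$-divisible group $G$ over a $\Zp$-scheme $S$, write $\cK_d(G)$ for the derived pullback of $\cK_d(\cO_\cB)$ to $S$.

\begin{maincorollary}\label{cor:C}
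For every $G/S$ of height $n$ and every $j$, the complex obtained by applying $\mathcal H^j$ to the terms of $\cK_d(G)$ is exact outside degree $d$, and is exact if $d>n$. This applies to every abelian scheme of relative dimension $g$, with $n=2g$.

For a Morava $E$-theory of height $n$, it recovers the Koszul property of the ring of power operations. The Koszul complexes then have canonical contractions by bimodule maps, which commute with the Morava stabilizer group.
\end{maincorollary}

In dimension one, all terms are vector bundles, and the vanishing above the height follows from Theorem~\ref{thm:A} by counting ranks. Neither statement carries over. Already for abelian surfaces, $R^1s_*\cO_{X_2}$ is nonzero and the schemes of long chains have excess dimension (Section~\ref{sec:example}). A rank count only shows that $\Lambda^d(\cO_\cB)$ is $p$-power torsion for $d>n$. The theorems therefore cannot be checked on the generic fibre or on the ordinary locus.

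Our method is to use such checks only for very short chains. The locus in $X_d\otimes\mathbf F_p$ where $G/H$ has $a$-number $b$ has codimension at least $b(b+1)/2$ (Proposition~\ref{prop:dimension}). This is just enough to construct transfers $\tr_a:\sA_a\sV\to\sA_{a+1}$ and to prove a few identities between them in the derived category. These identities persist under derived base change, and Section~\ref{sec:koszul} deduces Theorem~\ref{thm:A} from them formally. Theorem~\ref{thm:B} needs an additional divisibility property of $\tr_1$. With it we show that, on $\Lambda^d$, the invariant distribution of $H$ is supported on $G[p]$.

The transfers also give a closed description of the relations among power operations. Put $T=\phi_1\tr_1-1$, an endomorphism of $\sV^2$, and let $T_i$ be its action on the factors $i,i+1$ of $\sV^d$.

\begin{maintheorem}\label{thm:D}
One has $T(T+1)(T-p)=0$ and $T_1T_2T_1=T_2T_1T_2$. The summand $\sA_d$ of $\sV^d$ is the image of the symmetrizer $\sum_{\sigma\in\Sigma_d}T_\sigma$, where $T_\sigma$ is the product along a reduced word for $\sigma$. In particular, the ring of power operations of a Morava $E$-theory is the Nichols algebra of its weight-one bimodule with the transpose of $T$.
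\end{maintheorem}

\subsection*{Relation to previous work}
Strickland proves finite flatness of the subgroup schemes in dimension one and discusses the expected resolution \cite[Theorem~10.1 and Section~14]{StricklandSubgroups}. Rezk's proof for Morava $E$-theory \cite{RezkKoszul} uses the Bredon homology of partition complexes, computed by Arone, Dwyer and Lesh. The term ``modular isogeny complex'' and the case of elliptic curves are from \cite{RezkModular}. Senger and Sukarto prove Koszul theorems for operations modulo Lubin--Tate parameters \cite{SengerSukarto}. All these results concern dimension one. We know of no earlier Koszul theorem in higher dimension.

Taccani obtains his integral trace from Strickland's $K(n)$-local duality. Our construction is geometric, and its calculation on the ordinary locus extends his description by torsors \cite[Proposition~7.1]{Taccani}. Extending traces across codimension two is the method of Fakhruddin and Pilloni \cite{FP}. Density of the ordinary locus in spaces of isogenies is known for split Shimura data of Hodge type \cite[Proposition~2.3.1]{Lee}; we need a quantitative version. We are also aware of work of S.~Y.~Lee and Madapusi on derived spaces of isogenies and integral Hecke operators, which we have not consulted and do not use.

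The counts in Section~\ref{sec:dimension} are in the spirit of \cite{CEZB}, and their induction resembles that of \cite{EllingsrudLehn}. The homotopy of Section~\ref{sec:koszul} is modelled on the Jones--Wenzl recursion and on Koszul complexes of Hecke symmetries \cite{Gurevich}, with quantum integers replaced by functions on the space of isogenies.

\subsection*{Structure of the article}
Section~\ref{sec:background} fixes conventions. Sections~\ref{sec:dimension} and~\ref{sec:transfers} study short chains and construct the transfers. Sections~\ref{sec:koszul} and~\ref{sec:vanishing} prove Theorems~\ref{thm:A} and~\ref{thm:B}. Section~\ref{sec:power} proves Corollary~\ref{cor:C} and Theorem~\ref{thm:D}. The example of Section~\ref{sec:example} shows why derived functors are necessary.

\section{Background and notation}\label{sec:background}

Fix $p$ and $n\geq1$. Unless stated otherwise, finite groups are commutative, finite locally free group schemes of $p$-power order. They are killed by their order. The \emph{generic fibre} is the fibre over $\mathbf Q_p$.

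\subsection{Moduli of $p$-divisible groups}
For $m\geq2$, let $\cB_m$ be the stack of truncated Barsotti--Tate groups of level $m$ and height $n$ over $\Zp$. We use the following consequences of \cite[Th\'eor\`eme~4.4 and Corollaire~4.8]{Illusie}; see also \cite{Lau}.
\begin{enumerate}
\item The stack $\cB_m$ is smooth and of finite type, with affine diagonal. The truncations $\cB_{m+1}\to\cB_m$ are smooth and surjective.
\item If $G/\overline{\mathbf F}_p$ has dimension $c$, then $\Def(G)$ is the formal spectrum of a power series ring in $c(n-c)$ variables over $W(\overline{\mathbf F}_p)$. It is a miniversal deformation space of $G[p^m]$.
\end{enumerate}
The generic fibre of $\cB_m$ is $B\GL_n(\mathbf Z/p^m)$, so $\cB_m$ has relative dimension zero. Trivializing the coordinate ring presents it as the quotient of a scheme by a general linear group.

The limit of compatible smooth affine covers of the $\cB_m$ is an affine, faithfully flat map $u:U\to\cB$ from an affine scheme. We regard $\cB$, and the stacks representable over it, as derived stacks through this presentation. The stable $\infty$-category $D(\cB)$ of quasi-coherent complexes is defined by descent along $u$.

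\subsection{Chains and Hecke functors}
The map $s:X_d\to\cB$ is projective, being closed in a Grassmannian of $\cO(G[p^d])$. It is finite \'etale on generic fibres. Put
\[
 X_\alpha=X_{\alpha_1}\times_{t,\cB,s}\cdots\times_{t,\cB,s}X_{\alpha_q},
\]
and let $Z_\alpha$ be the corresponding derived fibre product. We write $1^i$ for a string of $i$ ones and omit parts equal to zero. Base change and the projection formula \cite[Proposition~3.10]{BFN} give $\sA_\alpha=Rs_*Lt^*$ for $Z_\alpha$. Global functions on $Z_\alpha$ therefore act on $\sA_\alpha$.

Each $X_\alpha$ is the flat pullback of a stack of finite type over $\cB_m$, for $m$ large. Statements about dimension, singularities and duality refer to these finite-level models and are checked on smooth charts. The map $t$ comes from a map from the level-$(m+d)$ model of $X_d$ to $\cB_m$.

The map $s$ has finite Tor-dimension because $\cB_m$ is smooth. So does $t$, since passing to the dual isogeny exchanges the two maps. Hence each $\sA_d$ preserves perfect complexes and has bounded cohomological amplitude.

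The category $\cE$ is idempotent complete and monoidal under composition. A functor written next to a morphism denotes whiskering; adjacent morphisms are composed. We say that $\partial:P\to Q$ has a \emph{split cokernel} if some $\pi=\partial g$ satisfies $\pi\partial=\partial$. Then $\pi$ is idempotent, and the image of $1-\pi$ is a cokernel of $\partial$ preserved by every additive functor.

\subsection{Invariant distributions}\label{sec:distributions}
For a finite group $H$, let $\cD_H=\cO(H)^\vee$. It is a commutative algebra under convolution, covariant in $H$, and a module over $\cO(H)$. Its translation-invariant elements form an invertible direct summand $J_H$, compatible with base change, and $\cO(H)\otimes J_H\to\cD_H$ is an isomorphism \cite{Pareigis}. Put $\Omega_H=J_H^{-1}$, with tautological section
\[
 \mu_H\in\cD_H\otimes\Omega_H.
\]
If $H'\subset H$, then $H\to H/H'$ is a torsor, and convolution identifies $J_{H'}\otimes\cD_{H/H'}$ with the $H'$-invariants in $\cD_H$. Thus convolution with $\mu_{H'}$ factors through $\cD_{H/H'}$, and
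\begin{equation}\label{eq:fubini}
 \Omega_{H'}\otimes\Omega_{H/H'}\simeq\Omega_H,\qquad \mu_{H'}*\mu_{H/H'}=\mu_H .
\end{equation}

Over a flat $\Zp$-scheme, we trivialize $J_H[1/p]$ by the counting measure $1_H=\sum_{x\in H}[x]$. Then $\mu_H=1_H$ and $\Omega_H$ is a fractional ideal. This ideal is $\cO$ for \'etale $H$. It is $|H|\cO$ for multiplicative $H$, since $1_H/|H|$ is then the delta function at the origin of the dual group.

\section{The dimension of spaces of short chains}\label{sec:dimension}

The $a$-number of $G$ over a perfect field of characteristic $p$ is
\[
 a(G)=\dim\Hom(\alpha_p,G[p])=\dim\Hom(G[p],\alpha_p).
\]
It vanishes exactly when $G$ is ordinary, a condition invariant under isogeny.

\subsection{Counting Dieudonn\'e modules}
We use contravariant Dieudonn\'e theory over $\Fq$, and put $\tau(D)=\dim D/(FD+VD)$. For the module of $H$, this is $\dim\Hom(\alpha_p,H)$. The \emph{mass} of a groupoid is the sum of $1/|\Aut|$ over its isomorphism classes. Implied constants below depend only on $n,d,m$.

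\begin{lemma}\label{lem:mass}
\begin{enumerate}
\item The Dieudonn\'e modules $D$ of length $d$ with $\tau(D)=b$ have mass $O(q^{-b(b+1)/2})$.
\item Fix $D$ of length $d\leq m$. Consider pairs $(M,\pi)$, where $M$ is the module of a point of $\cB_m(\Fq)$ and $\pi:M\to D$ is surjective. These pairs have mass $O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $b=0$, the group is a product of an \'etale group and a multiplicative group. Such groups of a fixed geometric type have mass one.

Let $b>0$, and let $k$ be the module $\Fq$ with $F=V=0$. For the Dieudonn\'e ring $\mathbb D=W(\Fq)[F,V]/(FV=VF=p)$, the sequence
\[
 0\longrightarrow\mathbb D\xrightarrow{r\mapsto(rV,-rF)}\mathbb D^2\xrightarrow{(x,y)\mapsto xF+yV}\mathbb D\longrightarrow k\longrightarrow0
\]
is exact, as one checks in each degree for $\deg F=1$, $\deg V=-1$. Consequently every $D'$ of finite length satisfies
\[
 |\Ext^1(k,D')|/|\Hom(k,D')|=|\Ext^2(k,D')|=q^{\tau(D')}.
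\]
The extensions of a module isomorphic to $k^b$ by one isomorphic to $D'$ therefore have mass $q^{b\tau(D')}/(|\GL_b(\Fq)|\,|\Aut D'|)$. Every $D$ with $\tau(D)=b$ is canonically such an extension, with $D'=FD+VD$. By induction on $d$, the contribution of the modules $D'$ with $\tau(D')=b'$ is $O(q^e)$, where
\[
 e=-b^2+bb'-\frac{b'(b'+1)}2=-\frac{b(b+1)}2-\frac{(b-b')(b-b'-1)}2\leq-\frac{b(b+1)}2 .
\]

(2) The module $M$ is free of rank $n$ over $W_m(\Fq)$. Modulo $p$, the kernel of each of $F,V$ is the image of the other. Choose $e_1,\ldots,e_c$ lifting a basis of $M/VM$ and $e'_{c+1},\ldots,e'_n$ lifting a basis of $M/FM$. Put $e'_i=Fe_i$ for $i\leq c$ and $e_i=Ve'_i$ for $i>c$. Then $(e_i)$ and $(e_i')$ are bases of $M$. There are at least $\kappa q^{mn^2}$ such framings, with $\kappa>0$ depending only on $n$. A framed module has no automorphisms, and is determined by $c$ and the matrix $g$ expressing $(e_i')$ in terms of $(e_i)$.

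The values of $\pi$ on the $n$ chosen elements can be prescribed in at most $|D|^n$ ways. They determine all $\pi(e_i)$ and $\pi(e_i')$, and the $\pi(e_i)$ must generate $D$. Each column of $g$ then lies in a prescribed fibre of a surjection $W_m(\Fq)^n\to D$. This leaves at most $q^{mn^2}/|D|^n$ matrices. Thus there are at most $(n+1)q^{mn^2}$ framed pairs, and the mass is at most $(n+1)/\kappa$.
\end{proof}

\begin{proposition}\label{prop:dimension}
For $b\geq0$, each of the following loci in $X_d\otimes\mathbf F_p$ has dimension at most $-b(b+1)/2$:
\[
 \dim\Hom(\alpha_p,H)\geq b,\qquad \dim\Hom(H,\alpha_p)\geq b,\qquad a(G/H)\geq b.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:mass}, the $\Fq$-points of the first locus have mass $O(q^{-b(b+1)/2})$. Cartier duality preserves masses, so part (1) of that lemma also holds for the second invariant, and the same bound follows for the second locus. Our stacks are quotients of schemes by general linear groups. The Lang--Weil estimate therefore gives the bound on dimensions.

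For the third locus, use the representable injection $X_d\to X_{d+n}$ given by $H\mapsto\widetilde H=p^{-1}H$. Since $p\widetilde H=H$ and $\widetilde H/H=(G/H)[p]$, we have $\dim\Hom(\widetilde H,\alpha_p)=a(G/H)$. The bound for the second locus applies.
\end{proof}

At a geometric point $(G,H)$ of characteristic $p$, put $b=a(G/H)$. The order-$p$ subgroups of $G/H$ are a $\mathbf P^{b-1}$ of copies of $\alpha_p$ and finitely many others. Since $H$ is a quotient of $\widetilde H$, we also have $\dim\Hom(H,\alpha_p)\leq b$. Thus
\begin{equation}\label{eq:fibres}
 \dim\{H'\supset H\text{ of index }p\},\quad \dim\{H'\subset H\text{ of index }p\}\ \leq\ \max(b-1,0).
\end{equation}

\subsection{Short chains are classical}

\begin{proposition}\label{prop:classical}
For every $a\geq0$, the stacks $X_a$, $X_{a,1}$, $X_{a,2}$ and $X_{a,1,1}$ are flat local complete intersections over $\Zp$ of relative dimension zero. Each coincides with the corresponding $Z_\alpha$.
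\end{proposition}

\begin{proof}
Let $\pi:G\to G'$ be an isogeny of degree $p^a$ over $\overline{\mathbf F}_p$. Put $N_0=c(n-c)$, where $c=\dim G$. By rigidity, the deformation space of $\pi$ is a closed formal subscheme of $\Def(G)\times\Def(G')$ \cite[Proposition~2.9]{RZ}. Let $I$ be its ideal and $\mathfrak m$ the maximal ideal. Apply Grothendieck--Messing theory \cite[Chapter~V, Theorem~1.6]{Messing} to the square-zero thickening between $I+\mathfrak m^r$ and $\mathfrak mI+\mathfrak m^r$. The obstruction to lifting $\pi$ is a matrix with $N_0$ entries, and these entries generate $(I+\mathfrak m^r)/(\mathfrak mI+\mathfrak m^r)$. For large $r$ this module is $I/\mathfrak mI$, so $I$ has $N_0$ generators.

Over a smooth chart of $\cB_m$ of relative dimension $N$, the completed local rings of $X_a$ are thus quotients of $W(\overline{\mathbf F}_p)[[x_1,\ldots,x_{N+N_0}]]$ by $N_0$ elements. By Proposition~\ref{prop:dimension}, the special fibre has dimension at most $N$. These elements and $p$ therefore form a regular sequence, proving the assertion for $X_a$.

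Consider the map $X_{a,1,1}\to X_{a+1}$ that retains the middle subgroup. By \eqref{eq:fibres}, it is finite over the ordinary locus. For $b\geq1$, the preimage of the locus $a(G/H)=b$ has dimension at most
\[
 2(b-1)-b(b+1)/2<0.
\]
Hence $X_{a,1,1}\otimes\mathbf F_p$ has dimension at most zero. It surjects onto $X_{a,1}\otimes\mathbf F_p$ and $X_{a,2}\otimes\mathbf F_p$ by representable maps, so the same holds for these stacks.

Locally over a smooth chart of $\cB_m$, the scheme $X_e$ is cut out in a projective space $\mathbf P^r$ by a regular sequence of length $r$. Its derived pullback to a flat local complete intersection $Y$ is the Koszul complex of these equations on $\mathbf P^r_Y$. If the classical pullback has fibres over $\Zp$ of the same dimension as those of $Y$, the equations remain regular and the quotient is flat. Apply this to $Y=X_a$ with $e=1,2$, and then to $Y=X_{a,1}$ with $e=1$.
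\end{proof}

Write $f_a:X_{a,1}\to X_{a+1}$ for the map that forgets the smaller subgroup. It induces $\phi_a$, and by derived base change it induces maps $Z_{\beta,a,1,\gamma}\to Z_{\beta,a+1,\gamma}$. Iterating from the left gives
\begin{equation}\label{eq:compose}
 Z_{a,1^i}\longrightarrow Z_{a+1,1^{i-1}}\longrightarrow\cdots\longrightarrow X_{a+i}.
\end{equation}
The classical map $X_{e,1,1}\to X_{e+2}$ factors through $X_{e,2}$ for each $e$. It follows that
\begin{equation}\label{eq:factor}
 \text{the composite \eqref{eq:compose} factors through }Z_{a,1^{k-1},2,1^{i-k-1}}\qquad(1\leq k<i).
\end{equation}
Apart from \eqref{eq:compose} and \eqref{eq:factor}, we use no composition law for derived isogenies.

\subsection{An example at height four}\label{sec:example}
Let $G$ be the $p$-divisible group of a product of two supersingular elliptic curves over $\overline{\mathbf F}_p$. Its subgroups $L$ of order $p$ form a $\mathbf P^1$. The quotient $G/L$ has $a$-number two for exactly $p^2+1$ choices of $L$, and $a$-number one otherwise \cite{Oort}. The reduced fibre of $X_2$ over $G$ is therefore a union of $p^2+1$ curves through the point $\ker F$.

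The tangent space there has dimension at most four, since it embeds in that of the deformation space of $G/\ker F$. If $r$ components of a connected reduced projective curve with $H^1(\cO)=0$ pass through a point, that point is seminormal and has embedding dimension $r$. As $p^2+1\geq5$, our curve has $H^1(\cO)\neq0$. The fibre is one-dimensional, so
\[
 R^1s_*\cO_{X_2}\neq0.
\]

Next consider chains of type $1^{2k}$ with $H_{2j}=\ker F^j$. They form a copy of $(\mathbf P^1)^k$, whereas the special fibre of $\Def(G)$ has dimension four. For $k\geq5$, the stack $X_{1^{2k}}$ is therefore not flat over $\Zp$. Thus Proposition~\ref{prop:classical} does not extend to long chains.

\section{Integral transfers}\label{sec:transfers}

\subsection{Extension from the ordinary locus}

\begin{lemma}\label{lem:extension}
Let $d\geq1$, and let each of $g:Y\to X_d$ and $g':Y'\to X_d$ be the identity or $f_{d-1}$. Let $P,P'$ be vector bundles on $Y,Y'$. A morphism $Rg_*P\to Rg'_*P'$ in $D(X_d)$ is determined by its generic fibre. A morphism on the generic fibre extends if it is integral at the ordinary points.

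The first assertion also holds when $g=g'$ is the map $X_{1,1,1}\to X_3$.
\end{lemma}

\begin{proof}
Work on a smooth chart, and let $\Delta\subset X_d\otimes\mathbf F_p$ be the non-ordinary locus. All schemes involved are Gorenstein of the same dimension. Grothendieck duality gives
\[
 \mathcal M:=R\mathcal Hom(Rg_*P,Rg'_*P')=R\mathcal Hom(C,\omega_{X_d}),\qquad
 C=Rg_*P\otimes^LRg'_*(P'^\vee\otimes\omega_{Y'}).
\]
The complex $C$ is bounded above. At a point $x\in\Delta$ with $a(G/H)=b$, it lies in degrees at most $2(b-1)$ by \eqref{eq:fibres}. By Proposition~\ref{prop:dimension}, the codimension of $x$ in $X_d$ is at least
\[
 1+b(b+1)/2\geq2b .
\]
Hence $\Delta\cap\operatorname{Supp}\mathcal H^k(C)$ has codimension at least $k+2$ for every $k$. Since $X_d$ is Cohen--Macaulay, the local cohomology of $R\mathcal Hom(\mathcal H^k(C)[-k],\omega_{X_d})$ along $\Delta$ lies in degrees at least two. The same therefore holds for $\mathcal M$.

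Off $\Delta$, both maps are finite and both direct images are $\Zp$-flat sheaves. Thus $\mathcal M$ has no negative cohomology, and sections of $\mathcal H^0(\mathcal M)$ extend uniquely across $\Delta$. The vanishing in negative degrees also lets morphisms descend from the chart. This proves the first two assertions.

For the last, let $e$ be the dimension of the space of complete flags in a group $H$ of order $p^3$. If $H=\alpha_p^3$, then $e=3$ and the point has codimension at least $7$. Otherwise the order-$p$ subgroups $L$ form a space of dimension at most one. At most one of them has $H/L\simeq\alpha_p^2$, because two would embed $H$ in $\alpha_p^4$. Hence $e\leq1$. If $e=1$, then $H$ has a subgroup or quotient $\alpha_p^2$, and the codimension is at least $4$. In every case the codimension is at least $2e+1$. The argument above then puts the local cohomology in degrees at least one, which gives injectivity.
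\end{proof}

On the generic fibre $f_a$ is finite \'etale, and its trace sums a function over the subgroups of index $p$. On $X_{1,1}$, write $L_1\subset H$ and $L_2=H/L_1$ for the two steps.

\begin{proposition}\label{prop:transfer}
The generic trace of $f_a$ extends uniquely to a morphism
\[
 \tr_a:Rf_{a*}\cO\longrightarrow\cO_{X_{a+1}}.
\]
The function $w_{a+1}=\tr_a(1)$ is a unit. Moreover, the generic operator $\phi_1\tr_1$ extends uniquely to a morphism
\[
 \Pi:Rf_{1*}\Omega_{L_1}\longrightarrow Rf_{1*}\Omega_{L_2}.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:extension}, it suffices to check integrality over the completed strict henselization $R$ of a chart of $\cB_m$ at an ordinary point. Lift the truncated group to an extension
\[
 0\longrightarrow G^0=\mu_{p^\infty}^c\longrightarrow G\longrightarrow Q=(\mathbf Q_p/\Zp)^{n-c}\longrightarrow0.
\]
Over a local Artinian $R$-algebra, a finite subgroup of $G$ has a connected part $L\subset G^0$ and an \'etale quotient $K\subset Q$. Both are rigid, and the subgroup amounts to a section of $G/L\to Q$ over $K$. Hence the finite $R$-scheme $X_d\otimes R$ is the disjoint union of schemes $X_{L,K}$, with $|L||K|=p^d$. Each is a torsor under the diagonalizable group
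\[
 D_{L,K}=\underline{\Hom}(K,G^0/L),\qquad |D_{L,K}|=|K|^c.
\]

The components of $X_{a,1}\otimes R$ over $X_{L,K}$ are of two kinds. If the smaller subgroup has invariants $(L,K')$, it is the preimage of $K'$, and the component maps isomorphically to $X_{L,K}$. If it has invariants $(L',K)$, it determines the larger subgroup, and the component is $X_{L',K}$. After a faithfully flat extension of $R$, its map to $X_{L,K}$ is the natural homomorphism $v:D_{L',K}\to D_{L,K}$. These groups have the same order. Fourier inversion on the generic fibre gives, for a character $\chi'$ of $D_{L',K}$,
\begin{equation}\label{eq:fourier}
 v_*\chi'=\frac{|D_{L',K}|}{|D_{L,K}|}\sum_{\chi\circ v=\chi'}\chi=\sum_{\chi\circ v=\chi'}\chi.
\end{equation}
This is integral, so $\tr_a$ exists.

The generic values of $w_{a+1}$ are among the integers $1+p+\cdots+p^{r-1}$, $1\leq r\leq n$. By flatness, it satisfies a monic polynomial over $\Zp$ with unit constant term. Thus it is a unit.

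Now let $a=1$. If $H$ is \'etale or multiplicative, both $\Omega_{L_i}$ are the same constant fractional ideal and $\Pi$ is integral. Otherwise $|L|=|K|=p$, and there is one component of each kind. Call their rings $\cO'$ and $\cO''$; on the first, $L_1$ is multiplicative, and on the second it is \'etale. By Section~\ref{sec:distributions}, we must show that
\[
 \begin{pmatrix}1&v_*\\v^*&v^*v_*\end{pmatrix}
 \quad\text{maps}\quad p\cO'\oplus\cO''\quad\text{into}\quad\cO'\oplus p\cO''.
\]
The kernel $\underline{\Hom}(K,L)$ of $v$ has order $p$, so its cokernel has order $p$. The sum in \eqref{eq:fourier} therefore has $0$ or $p$ terms. Hence $v^*v_*$ is divisible by $p$, as required.
\end{proof}

\subsection{Identities between transfers}
We also write $\tr_a:\sA_a\sV\to\sA_{a+1}$ for the induced morphism in $\cE$. Then $\tr_a\phi_a=w_{a+1}$, so $\phi_a$ is split injective. The maps $\phi_0$ and $\tr_0$ are identities. On the generic fibre, $T=\phi_1\tr_1-1$ sums over the \emph{other} subgroups of order $p$ in a group of order $p^2$.

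\begin{proposition}\label{prop:exchange}
For $a\geq1$,
\begin{equation}\label{eq:exchange}
 \boxed{\phi_a\tr_a=1+(\tr_{a-1}\sV)(\sA_{a-1}T)(\phi_{a-1}\sV)}\qquad\text{on }\sA_a\sV.
\end{equation}
\end{proposition}

\begin{proof}
The stacks $Z_{a,1}$, $Z_{a-1,2}$ and $Z_{a-1,1,1}$ are classical and map compatibly to $X_{a+1}$. Both sides are therefore induced by endomorphisms of $Rf_{a*}\cO$ in $D(X_{a+1})$. By Lemma~\ref{lem:extension}, we may compare them on the generic fibre.

Let $\xi$ be a function on the index-$p$ subgroups of $H$. At $H'$, the left side gives $\sum_{H''}\xi(H'')$. The last term on the right sums $\xi(H'')$ over pairs $(C,H'')$ with $H''\neq H'$ and $C$ of index $p$ in both. Each such $H''$ occurs once, with $C=H'\cap H''$.
\end{proof}

Let $\beta\in\Gamma(X_{1,1},\Omega_{L_2})$ be the image of $\mu_{L_2}$ under the augmentation. Generically $\beta=p$.

\begin{proposition}\label{prop:haar}
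On $X_2$, the composite
\[
 Rf_{1*}\cO\xrightarrow{\mu_{L_1}}\cD_H\otimes Rf_{1*}\Omega_{L_1}\xrightarrow{1\otimes\Pi}\cD_H\otimes Rf_{1*}\Omega_{L_2}\longrightarrow Rf_{1*}(\cD_{L_2}\otimes\Omega_{L_2})
\]
equals $\mu_{L_2}T+[0]\otimes\beta$.
\end{proposition}

\begin{proof}
Again it suffices to work generically. At a subgroup $L'$, the composite sends $\xi$ to the image of $\sum_L\xi(L)1_L$ in $\cD_{H/L'}$. The measure $1_L$ maps to $1_{H/L'}$ if $L\neq L'$, and to $p[0]$ if $L=L'$.
\end{proof}

These are identities between morphisms of complexes on $X_{a+1}$ and $X_2$. They remain valid after pullback to any $Z_\alpha$ and tensoring with any complex on the base of the pulled-back map.

\section{The Koszul contraction}\label{sec:koszul}

Let $w_{a,i}$ be the pullback of $w_{a+i}$ to $Z_{a,1^i}$ along \eqref{eq:compose}, and put $w_{0,0}=0$. A function on $Z_{1^i}$ is regarded as a function on any longer chain through its last $i$ steps. Put
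\[
 \gamma_{i+1}=w_{0,i+1}-w_{0,i}\in H^0(Z_{1^{i+1}},\cO).
\]
Generically, $\gamma_{i+1}$ counts the index-$p$ subgroups of the total kernel that do not contain the first step.

\begin{lemma}\label{lem:functions}
For $a\geq1$ and $i\geq0$, one has $w_{a,i}=w_{0,i}+\tr_{a-1}(\gamma_{i+1})$ on $Z_{a,1^i}$.
\end{lemma}

\begin{proof}
Define $\gamma'_1=1$ and $\gamma'_{i+1}=T_1(\gamma'_i)$, where $T_1$ acts on functions on $Z_{1^{i+1}}$. We claim that
\[
 w_{a,i}=\gamma'_1+\cdots+\gamma'_i+\tr_{a-1}(\gamma'_{i+1}).
\]
For $i=0$ this is the definition of $w_a$. For $i>0$, pull the formula for $w_{a+1,i-1}$ back to $Z_{a,1^i}$. By \eqref{eq:exchange}, its last term becomes
\[
 \phi_a\tr_a(\gamma'_i)=\gamma'_i+\tr_{a-1}(\gamma'_{i+1}),
\]
which proves the claim. Taking $a=1$ gives $w_{0,i+1}=\gamma'_1+\cdots+\gamma'_{i+1}$. Thus $\gamma'_i=\gamma_i$ for all $i$.
\end{proof}

We construct $\Lambda^i$ as a split cokernel of
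\begin{equation}\label{eq:relations}
 \bigoplus_{k=1}^{i-1}\sV^{k-1}\sA_2\sV^{i-k-1}\xrightarrow{\ \phi_1\ }\sV^i,
\end{equation}
starting with $\Lambda^0=1$ and $\Lambda^1=\sV$. Whenever these cokernels exist, there are projections $\rho_i:\sV\Lambda^{i-1}\to\Lambda^i$ and maps
\[
 \partial=(\sA_{a-1}\rho_{i+1})(\phi_{a-1}\Lambda^i):\sA_a\Lambda^i\longrightarrow\sA_{a-1}\Lambda^{i+1}.
\]
Two successive pullbacks from $\sA_a$ factor through $\sA_{a-2}\phi_1$ by \eqref{eq:factor}, so $\partial^2=0$. By \eqref{eq:factor} again, multiplication by $w_{a,i}$ and by its inverse descends to $\sA_a\Lambda^i$. We denote this automorphism by $w$; it commutes with $\partial$. Similarly, $\gamma_{i+1}$ acts on $\sV\Lambda^i$.

\begin{proposition}\label{prop:homotopy}
The map \eqref{eq:relations} has a split cokernel for every $i$. There are maps $\iota_i:\Lambda^i\to\sV\Lambda^{i-1}$ such that the maps
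\[
 h=(\tr_a\Lambda^{i-1})(\sA_a\iota_i):\sA_a\Lambda^i\longrightarrow\sA_{a+1}\Lambda^{i-1}
\]
satisfy, in every positive weight $a+i$,
\begin{equation}\label{eq:laplace}
 \boxed{\partial h+h\partial=w.}
\end{equation}
\end{proposition}

\begin{proof}
Put $\iota_1=1$ and $\theta_0=\gamma_1=1$. Once $\iota_j$ is defined, put
\[
 \theta_j=\gamma_{j+1}-(\sV\rho_j)(T\Lambda^{j-1})(\sV\iota_j):\sV\Lambda^j\longrightarrow\sV\Lambda^j.
\]
Suppose that $\Lambda^j$ and $\iota_j$ have been constructed for $j\leq i$, and that
\begin{equation}\label{eq:induction}
 \rho_j\iota_j=w,\qquad \iota_j\rho_j=\theta_{j-1}\qquad(1\leq j\leq i).
\end{equation}
This holds for $i=1$.

For $a\geq1$ and $1\leq j\leq i$, identity \eqref{eq:exchange} gives the following equalities on $\sA_a\Lambda^j$:
\[
 \begin{aligned}
 \partial h&=(\sA_a\rho_j)(\phi_a\tr_a\Lambda^{j-1})(\sA_a\iota_j)\\
 &=\sA_a(\rho_j\iota_j)+(\tr_{a-1}\Lambda^j)\bigl(\sA_{a-1}(\gamma_{j+1}-\theta_j)\bigr)(\phi_{a-1}\Lambda^j).
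 \end{aligned}
\]
The first term is multiplication by $w_{0,j}$. By the projection formula, the term containing $\gamma_{j+1}$ is multiplication by $\tr_{a-1}(\gamma_{j+1})$. Lemma~\ref{lem:functions} now gives
\begin{equation}\label{eq:almost}
 \partial h+(\tr_{a-1}\Lambda^j)(\sA_{a-1}\theta_j)(\phi_{a-1}\Lambda^j)=w .
\end{equation}
This also holds for $j=0$, where $h=0$ and $\tr_{a-1}\phi_{a-1}=w_a$.

If $j<i$, the second term in \eqref{eq:almost} is $h\partial$ by \eqref{eq:induction}. Thus \eqref{eq:laplace} holds on $\sA_a\Lambda^j$. In particular, the map $\partial:\sA_2\Lambda^{i-1}\to\sV\Lambda^i$ satisfies
\[
 \partial h\partial=\partial(w-\partial h)=w\partial.
\]
Hence $\pi=\partial w^{-1}h$ satisfies $\pi\partial=\partial$, and this map has a split cokernel. It is the required cokernel $\Lambda^{i+1}$ of \eqref{eq:relations}.

Taking $j=i$ and $a=1$ in \eqref{eq:almost} gives $\theta_i=w-\partial h$. Therefore $\theta_i\partial=0$, and $\theta_i=\iota_{i+1}\rho_{i+1}$ for a unique $\iota_{i+1}$. Moreover, $\rho_{i+1}\theta_i=w\rho_{i+1}$, so $\rho_{i+1}\iota_{i+1}=w$. This proves \eqref{eq:induction} for $i+1$. Finally, the case $a=0$ of \eqref{eq:laplace} is the first identity in \eqref{eq:induction}.
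\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Since $w$ is an automorphism commuting with $\partial$, equation \eqref{eq:laplace} shows that the Koszul complexes of positive weight are contractible.

\smallskip
\noindent\emph{Step 1: construct the maps $\phi_{a,b}$.}
Define $j_0=j_1=1$ and $j_{a+1}=(j_a\sV)\phi_a:\sA_{a+1}\to\sV^{a+1}$. These maps are split injective. Let $r_k$ be the projection $\rho_2:\sV^2\to\Lambda^2$ applied to the factors $k,k+1$. Then $r_kj_b=0$ by \eqref{eq:factor}.

We claim that $j_b$ is the common kernel of $r_1,\ldots,r_{b-1}$, even after whiskering on either side. By induction, a map $x$ killed by these projections has the form $(j_{b-1}\sV)x'$. Then
\[
 (j_{b-2}\Lambda^2)\partial x'=r_{b-1}x=0,
\]
so $\partial x'=0$. Contractibility shows that $x'$ factors through $\phi_{b-1}$, proving the claim.

Thus $j_{a+b}$ factors through both $\sA_a\sV^b$ and $\sV^a\sA_b$. These summands are defined by commuting idempotents, whose product has image $\sA_a\sA_b$. There is consequently a unique $\phi_{a,b}$ with
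\[
 (j_a\sV^b)(\sA_aj_b)\phi_{a,b}=j_{a+b}.
\]
This characterization gives coassociativity and $\phi_{a,1}=\phi_a$. Conversely, any coassociative family extending the $\phi_a$ satisfies it, by induction on $b$.

\smallskip
\noindent\emph{Step 2: compare the two complexes.}
The differential of $\cK_d$ is the alternating sum of all ways to split one part of a composition. Its last map is \eqref{eq:relations} up to signs, so projection gives a chain map $\cK_d\to\Lambda^d[-d]$. Put $\cK_0=1$ and
\[
 \mathcal C_d=\bigoplus_{a=0}^d\sA_a\cK_{d-a}.
\]
Give it the differential $\sum_{b=1}^a\phi_{a-b,b}-\partial_{\cK}$, where $\phi_{0,a}$ is the identity. The terms with $a\geq1$ form a shifted copy of $\cK_d$, and $\mathcal C_d$ is the cone of the identity of that copy. It is therefore contractible.

The projections $\cK_{d-a}\to\Lambda^{d-a}[-(d-a)]$ kill all terms with $b\geq2$. They define a chain map from $\mathcal C_d$ to the Koszul complex, compatible with the filtrations by $a$. By induction on $d$, it is a homotopy equivalence on each graded piece with $a\geq1$. Both total complexes are contractible, so it is a homotopy equivalence on the piece $a=0$ as well.
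\end{proof}

\section{Vanishing above the height}\label{sec:vanishing}

Fix $d\geq1$. For a composition $\alpha$ of $d$, put $Z^U_\alpha=U\times_\cB Z_\alpha\times_\cB U$, using both source and target. We use the derived schemes
\[
 Y_j=Z^U_{j,1^{d-j}}\quad(1\leq j\leq d),\qquad
 \widehat Y_k=Z^U_{1^{k-1},2,1^{d-k-1}}\quad(1\leq k<d).
\]
There are maps $Y_1\to Y_2\to\cdots\to Y_d$. By \eqref{eq:factor}, the map $Y_1\to Y_j$ factors through $\widehat Y_k$ for $k<j$.

Write $L_1,\ldots,L_d$ for the steps of the chain, and $H_j$ for the subgroup pulled back from $X_j$ through $Y_j$. We use these groups only through the bundles $\cD$ and $\Omega$ and the maps between them. All these data are pulled back from the classical stacks of Proposition~\ref{prop:classical}.

Let $R=\cO(U)$ act through the source, and put
\[
 B=\cD_{G[p^d]},\qquad B_1=\cD_{G[p]}\subset B.
\]
These are finite projective $R$-algebras, and $B_1$ is a direct summand as an $R$-module. Let $\mu_j$ be the image of $\mu_{H_j}$ in $B\otimes\Omega_{H_j}$.

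For a complex $M$ on $Y_1$, or pulled back to it, write $\rH(M)=H^*(Y_1,M)$. If $M\in D(Y_j)$, let $\rN_j(M)\subset\rH(M)$ be the sum of the images of $H^*(\widehat Y_k,M)$ for $k<j$. The operators $T_k$, $k<j$, act on $\rH(M)$, and
\begin{equation}\label{eq:sign}
 T_k\xi\equiv-\xi\pmod{\rN_j(M)}.
\end{equation}

\begin{lemma}\label{lem:affine}
The scheme $Y_d$ is affine. The image $\overline\mu_d$ of $\mu_d$ in $(B/B_1)\otimes\Omega_{H_d}$ vanishes precisely on the closed subscheme where $H_d\subset G[p]$.
\end{lemma}

\begin{proof}
The scheme $Y_d$ is classical and classifies isogenies $\pi:G\to G'$ of degree $p^d$ between the two pullbacks of the universal group to $U\times U$. Pairs of homomorphisms $(\pi,\pi')$ with both composites equal to $p^d$ form an affine scheme, being a closed subscheme of a limit of affine schemes. For such a pair, $\pi$ is an epimorphism, and the orders of the two kernels on each geometric fibre have product $p^{nd}$. Impose the closed conditions
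\[
 \operatorname{Fitt}_{p^d-1}\cO(\ker\pi)=0,\qquad \operatorname{Fitt}_{p^{(n-1)d}-1}\cO(\ker\pi')=0.
\]
They force $\ker\pi$ to have order exactly $p^d$ on every fibre, and then to be locally free. Conversely, an isogeny of degree $p^d$ determines a unique pair satisfying them. Hence $Y_d$ is affine.

The submodule $B_1$ is stable under multiplication by $\cO(G[p^d])$, and $J_{H_d}$ generates $\cD_{H_d}$ under this action. After any base change, therefore, $J_{H_d}\subset B_1$ if and only if $\cD_{H_d}\subset B_1$. The latter means that $H_d\subset G[p]$.
\end{proof}

The first step $L_1$ lies in $G[p]$. The next lemma uses $\Pi$ to carry its invariant distribution along the chain while keeping it supported on $G[p]$.

\begin{lemma}\label{lem:transport}
Let $M\in D(Y_j)$ and $\xi\in\rH(M)$. For $1\leq k\leq j$, put $\xi_k=T_{k-1}\cdots T_1\xi$. There is a class
\[
 y_k\in\rH(\cD_{H_k}\otimes\Omega_{L_k}\otimes M)
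\]
with the following properties.
\begin{enumerate}
\item Its image under $\cD_{H_k}\to\cD_{L_k}$ is $\mu_{L_k}\xi_k$.
\item Its image $\overline y_k$ in $B\otimes_R\rH(\Omega_{L_k}\otimes M)$ lies in $B_1\otimes_R\rH(\Omega_{L_k}\otimes M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $y_1=\mu_{L_1}\xi$. Suppose $k<j$ and $y_k$ is given. Both $M$ and $\cD_{H_{k+1}}$ are pulled back from $\widehat Y_k$, so $\Pi$ on the steps $k,k+1$ acts with these coefficients. Include $\cD_{H_k}$ in $\cD_{H_{k+1}}$, and put
\[
 y_{k+1}=\Pi(y_k)-[0]\otimes\beta\xi_k\in\rH(\cD_{H_{k+1}}\otimes\Omega_{L_{k+1}}\otimes M).
\]

Let $C=H_{k+1}/H_{k-1}$, with $H_0=0$. The projection $\cD_{H_{k+1}}\to\cD_C$ is defined on $\widehat Y_k$, so it commutes with $\Pi$. It sends $y_k$ to the image of $\mu_{L_k}\xi_k$. By Proposition~\ref{prop:haar}, the image of $\Pi(y_k)$ under the further projection to $\cD_{L_{k+1}}$ is
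\[
 \mu_{L_{k+1}}T_k\xi_k+[0]\otimes\beta\xi_k.
\]
This proves (1) for $k+1$.

The inclusion $\cD_{H_{k+1}}\to B$ is also defined on $\widehat Y_k$. Hence $\overline y_{k+1}=(1\otimes\Pi)\overline y_k-[0]\otimes\beta\xi_k$. Since $[0]\in B_1$, property (2) follows.
\end{proof}

\begin{proposition}\label{prop:support}
For $1\leq j\leq d$, $M\in D(Y_j)$ and $\xi\in\rH(M)$,
\begin{equation}\label{eq:support}
 \mu_j\xi\in B_1\otimes_R\rH(\Omega_{H_j}\otimes M)+B\otimes_R\rN_j(\Omega_{H_j}\otimes M).
\end{equation}
Consequently, for $M\in D(Y_d)$, the module $\rH(M)/\rN_d(M)$ is annihilated by the ideal of the locus $H_d\subset G[p]$.
\end{proposition}

\begin{proof}
The case $j=1$ holds because $H_1\subset G[p]$. Assume \eqref{eq:support} for $j$, and let $M\in D(Y_{j+1})$. The section $\mu_{j+1}$ is defined on $Y_{j+1}$, so it carries $\rN_{j+1}(M)$ into $B\otimes\rN_{j+1}(\Omega_{H_{j+1}}\otimes M)$. By \eqref{eq:sign}, we may therefore replace $\xi$ by $\xi_{j+1}=T_j\cdots T_1\xi$.

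Take $y_{j+1}$ from Lemma~\ref{lem:transport}. Its first property and \eqref{eq:fubini} give
\[
 \mu_{j+1}\xi_{j+1}=\mu_j*\overline y_{j+1}.
\]
By its second property, $\overline y_{j+1}=\sum_ib_i\otimes\eta_i$ with $b_i\in B_1$ and $\eta_i\in\rH(\Omega_{L_{j+1}}\otimes M)$. The complex $\Omega_{L_{j+1}}\otimes M$ is defined on $Y_j$, so the inductive hypothesis applies to each $\eta_i$. The isomorphism $\Omega_{H_j}\otimes\Omega_{L_{j+1}}\simeq\Omega_{H_{j+1}}$ is also defined on $Y_j$. Thus the resulting submodule $\rN_j$ lies in $\rN_{j+1}(\Omega_{H_{j+1}}\otimes M)$. Since $B_1$ is closed under convolution, \eqref{eq:support} follows for $j+1$.

By Lemma~\ref{lem:affine}, every element of the ideal in question has the form $\nu(\overline\mu_d)$ for a map $\nu:(B/B_1)\otimes\Omega_{H_d}\to\cO$ on $Y_d$. Applying $\nu$ to the case $j=d$ of \eqref{eq:support} gives $\nu(\overline\mu_d)\xi\in\rN_d(M)$.
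\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose $d>n$. The locus $H_d\subset G[p]$ is empty. For $M\in D(U)$, pulled back to $Y_d$ through the target, the split cokernel presentation \eqref{eq:relations} and Proposition~\ref{prop:support} give
\[
 H^*(U,u^*\Lambda^d(u_*M))=\rH(M)/\rN_d(M)=0.
\]
Thus $\Lambda^d(u_*M)=0$.

The functor $\Lambda^d$ is exact, and has bounded amplitude as a summand of $\sV^d$. For a quasi-coherent sheaf $M_0$ on $\cB$, define sheaves $M_k$ by the exact sequences
\[
 0\longrightarrow M_k\longrightarrow u_*u^*M_k\longrightarrow M_{k+1}\longrightarrow0.
\]
Then $\Lambda^d(M_0)\simeq\Lambda^d(M_k)[-k]$ for all $k$, so bounded amplitude forces $\Lambda^d(M_0)=0$. Truncation and bounded amplitude then give $\Lambda^d=0$ on all complexes. Together with Theorem~\ref{thm:A}, this proves the contractibility of $\cK_d$ and \eqref{eq:resolution}.

For any $d$, the complex $\Lambda^d(\cO_\cB)$ is a summand of the perfect complex $\sV^d(\cO_\cB)$. Its rank $\ell_d$ can be computed on the generic fibre. There $X_a$ has degree $r_a$, the number of order-$p^a$ subgroups of $(\mathbf Q_p/\Zp)^n$, and $\sum_ar_ax^a=\prod_{i=0}^{n-1}(1-p^ix)^{-1}$. The Koszul complexes give
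\[
 \sum_d\ell_d(-x)^d=\prod_{i=0}^{n-1}(1-p^ix).
\]
The $q$-binomial theorem yields the stated ranks.
\end{proof}

\section{Power operations and the Yang--Baxter equation}\label{sec:power}

Let $E$ be a Morava $E$-theory of height $n$, with $\cO=\pi_0E$, and let $\cO_d$ classify the order-$p^d$ subgroups of its formal group. The source and target make $\cO_d$ an $\cO$-bimodule. The ring of additive power operations is
\[
 \mathcal A=\bigoplus_{d\geq0}\mathcal A[d],\qquad\mathcal A[d]=\Hom_{\cO,s}(\cO_d,\cO),
\]
with multiplication dual to composition of isogenies. This identification is due to Strickland and to Ando, Hopkins and Strickland; see \cite{StricklandSymmetric}, \cite[Theorem~B]{RezkCongruence} and the account in \cite[Section~8]{Taccani}. It is the only topological input in this section. The ring is \emph{Koszul} if its reduced bar complex of weight $d$ has homology only in degree $d$ \cite{RezkKoszul}.

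\begin{proof}[Proof of Corollary~\ref{cor:C}]
Evaluation on $\cO_\cB$, derived pullback and $\mathcal H^j$ are additive functors. They preserve the homotopy equivalences of Theorems~\ref{thm:A} and~\ref{thm:B}, which proves the first assertion.

Consider the open substack of $\cB$ on which the dimension in characteristic $p$ is at most one. It is stable under isogeny, and all its $a$-numbers are at most one. There $X_1$ is quasi-finite over $\cB$, hence so is every $X_d$. Each $X_d$ is projective and Cohen--Macaulay over a regular base of the same dimension, and is therefore finite flat. Thus all $Z_\alpha$ are classical there. The uniqueness argument of Theorem~\ref{thm:A} identifies $\phi_{a,b}$ with the geometric pullback.

For the universal deformation defining $E$, the complex $\cK_d(G)$ is consequently the source dual of the weight-$d$ bar complex of $\mathcal A$. It is a complex of finite free modules, split exact below degree $d$, so $\mathcal A$ is Koszul. The contraction $w^{-1}h$ is built from pullbacks, transfers and multiplication by functions on spaces of chains. Each of these is linear for both the source and the target action of $\cO$. Each is defined over $\cB$, and so commutes with automorphisms of the formal group and its ground field.
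\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
By Lemma~\ref{lem:extension}, the two relations may be checked on the generic fibres of $X_2$ and $X_3$. On a cyclic group of order $p^2$ we have $T=0$. On an elementary abelian group, $T$ is the adjacency operator of the complete graph on $p+1$ vertices, with eigenvalues $p$ and $-1$. This proves the cubic relation.

For a cyclic group of order $p^3$, both $T_i$ vanish. For an elementary abelian group, the braid relation is that of the Hecke algebra of $\GL_3(\mathbf F_p)$. In the remaining case $H\simeq\mathbf Z/p^2\times\mathbf Z/p$, the operator $T_1$ involves only flags with $H_2=H[p]$, and $T_2$ only flags with $H_1=pH$. Since $T_2$ always changes $H_2$ and $T_1$ always changes $H_1$, both triple products vanish.

Define $q_1=1$ and $q_{a+1}=\tr_a(q_a\sV):\sV^{a+1}\to\sA_{a+1}$. These maps are split surjective. Induction on $a$ using \eqref{eq:exchange} gives
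\[
 (j_a\sV)\phi_a\tr_a=(1+T_a+T_{a-1}T_a+\cdots+T_1\cdots T_a)(j_a\sV).
\]
The words on the right are the minimal coset representatives for $\Sigma_{a+1}/\Sigma_a$. Hence
\[
 j_dq_d=\sum_{\sigma\in\Sigma_d}T_\sigma,
\]
and the image of this operator is $\sA_d$.

For Morava $E$-theory, the transpose of $j_d$ is the multiplication $\mathcal A[1]^{\otimes d}\to\mathcal A[d]$, and the transpose of $q_d$ is injective. Thus $\mathcal A$ is the quotient of the tensor algebra of $\mathcal A[1]$ by the kernels of the symmetrizers of the transpose of $T$. This is the definition of the Nichols algebra \cite{AS}, applied to a Yang--Baxter operator that need not be invertible.
\end{proof}

\begin{remark}
In dimension at most one, restriction maps the vector bundle $\Lambda^d(\cO_\cB)$ onto the top cohomology of the complex of chains inside $G[p]$. This map is an isomorphism generically, hence everywhere, and gives the Steinberg description of $\Lambda^d$. In higher dimension, Proposition~\ref{prop:support} shows that $\Lambda^d$ is supported on the subgroups of $G[p]$. We do not prove that it is the Steinberg summand of the cohomology of the classical parahoric models. Isogenies respecting a polarization are also not treated.
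\end{remark}

\section*{Statement on the use of generative AI}
This manuscript, including its proofs, was written by an AI system. It has not been refereed.

\end{document}
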